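\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Gal}{\operatorname{Gal}}
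\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ol}{\overline}
\newcommand{\dq}{/\mkern-5mu/}
\newcommand{\tqed}{\leavevmode\unskip\penalty9999\hbox{}\nobreak\hfill\quad\hbox{$\triangleleft$}}

\begin{document}

\title{The fp-type of commutative $MU$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, at any prime, an $\bbE_\infty$ algebra over $MU$ of fp-type $n\geq 0$ exists if and only if $n\leq 2$. In particular, for $n\geq 3$, no nonzero finite sum of suspensions of $BP\langle n\rangle$ is an $\bbE_\infty$ algebra over $MU$. The obstruction is already present for $\bbH_\infty$ structures. It comes from an algebraic theorem: when $n\geq 3$, a graded family of formal group laws which is finite and surjective over $\Spec\bbZ_p[v_1,\ldots,v_n]$ cannot be closed under Lubin's quotients by finite subgroups.
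\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, and let $R$ be a complex oriented ring spectrum. The orientation makes $\Spec\pi_{2\ast}R$ into the base of a family of formal group laws. If $MU\rightarrow R$ is a map of $\bbE_\infty$ rings, or only of $\bbH_\infty$ rings, then power operations force this family to be closed under quotients by finite subgroups. Formal families with this property exist at every height, by work of Ando \cite{ando} and Zhu \cite{zhu}. We are concerned with whether there are complete algebraic families.

The corresponding finiteness condition on spectra is due to Mahowald--Rezk \cite{mr}. A bounded below $p$-complete spectrum $R$ has \textit{fp-type $n$} if the $p$-local finite spectra $X$ for which $\bigoplus_j\pi_j(R\wedge X)$ is finite are exactly those of type greater than $n$. The basic example is $BP\langle n\rangle_p^\wedge$, and rings of fp-type $n$ are the subject of the higher Lichtenbaum--Quillen conjecture of Ausoni and Rognes; see the introduction of \cite{hw}. Integral homology, connective $K$-theory, and topological modular forms with level structure provide $\bbE_\infty$ algebras over $MU$ of fp-types $0$, $1$, and $2$, and Hahn--Wilson \cite{hw} construct $\bbE_3$ algebras over $MU$ of every fp-type. To our knowledge it has been open whether there is an $\bbE_\infty$ algebra over $MU$ of any fp-type $n\geq 3$, and even whether some form of $BP\langle 3\rangle$ is one. We settle this as follows.

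\begin{theorem*}[Theorem \ref{thm:main}]
Let $R$ be an $\bbH_\infty$ ring of fp-type $n$. If there is an $\bbH_\infty$ map $MU\rightarrow R$, then $n\leq 2$.
\tqed
\end{theorem*}

There is no restriction on $p$, and $\pi_\ast R$ is not assumed to be even, torsion-free, or regular.

\subsection{Conventions}

A \textit{law} is a one-dimensional commutative formal group law over a $\bbZ_p$-algebra. Laws are classified by $\bbL=\bbZ_p\otimes\pi_\ast MU$, in which elements of degree $2j$ are said to have \textit{weight} $j$. Write $v_i\in\bbL$ for the coefficient of $x^{p^i}$ in the $p$-series, and $I_h=(p,v_1,\ldots,v_{h-1})$. For a law $F$, the ideal $I_h(F)$ depends only on the isomorphism class of $F$. Given a unit $\lambda$, set
\[
(\lambda\cdot F)(x_1,x_2)=\lambda^{-1}F(\lambda x_1,\lambda x_2).
\]
This multiplies coefficients of weight $j$ by $\lambda^j$. We identify the points of $\lambda\cdot F$ with those of $F$ by the isomorphism $x\mapsto\lambda x$. Write $F^{(c)}$ for the series whose coefficients are the $c$th powers of those of $F$, and $aF$ for the base change of $F$ along a ring map $a$.

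\subsection{Algebra}

Sections \ref{sec:isogenies}--\ref{sec:divisibility} involve no homotopy theory, and are devoted to the following statement.

\begin{theorem*}[Theorem \ref{thm:cone}]
Let $S$ be a graded quotient of $\bbL$ such that $\bbZ_p[v_1,\ldots,v_n]\rightarrow S$ is finite and injective. Suppose that the laws of height $n$ classified by maps out of $S$ are closed under quotients by finite subgroups, in the sense of Definition \ref{def:cone}. Then $n\leq 2$.
\tqed
\end{theorem*}

The idea of the proof is this. Set $t=n-1$. The locus of height at least $t$ in $\Proj S$ is a complete curve, on which the tautological line bundle $\omega$ has positive degree. Near this curve, dividing by a subgroup $H$ of the formal group pulls $\omega$ back to $\omega^{|H|}$. Dividing by all of the $p^r$-torsion defines a self-map $\Psi^r$ of degree $p^{rt}$. A form of Serre--Tate theory shows that any two points in a fiber of $\Psi^r$ already become equal after dividing by a subgroup of order $p^r$. This allows $\omega^{p^r}$ to be descended along $\Psi^r$, and the result is a $p^{r(t-1)}$th root of $\omega$. When $t\geq 2$, a line bundle of nonzero degree cannot have such roots for all $r$.

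As $S$ may be arbitrarily singular, we carry out the descent over a function field. Two things must then be controlled. One is the behavior at the points of height $n$, treated in Proposition \ref{prop:theta}. The other is the ramification of $\Psi^r$, which we bound independently of $r$ in Proposition \ref{prop:ram}.

\subsection{Applications}

In Section \ref{sec:rings} we verify that, for $R$ as in the first theorem, the image of $\bbL\rightarrow\pi_\ast R$ satisfies the hypotheses of the second. We also compare the result with earlier work on the spectra $BP\langle n\rangle$.

\section{Isogenies}\label{sec:isogenies}

We begin with Lubin's quotients and Ando's norm-coherent laws, and use these to describe a family closed under isogenies near its points of greatest height.

\subsection{Quotients}

\begin{defn}
An \textit{adic domain} is a Noetherian domain $Q$ of characteristic zero which is complete with respect to a chosen proper radical ideal $\fn$ containing $p$. It is \textit{local} if $\fn$ is maximal, and then we write $\fn=\fm_Q$. A law $F$ over $Q$ has \textit{height} $h\geq 1$ if $I_h(F)\subset\fn$ and $v_h(F)$ is a unit. A \textit{subgroup} of $F$ is a finite subgroup of $(\fn,+_F)$.
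\tqed
\end{defn}

A domain which is a finite extension of an adic domain is again one, and we pass to such extensions without comment when discussing subgroups. Thus, by Weierstrass preparation, a law of height $h$ has subgroups $F[p^r]\cong(\bbZ/p^r)^h$. Given a subgroup $H$, set
\[
f_H(x)=\prod_{\xi\in H}(x+_F\xi).
\]

\begin{lemma}[cf.\ \cite{lubin}]\label{lem:lubin}
There is a unique law $F/H$ for which $f_H\colon F\rightarrow F/H$ is a homomorphism. Its formation commutes with continuous injections of adic domains. Moreover,
\begin{enumerate}
\item $(F/H)/(H'/H)=F/H'$ for $H\subset H'$, and $(\lambda\cdot F)/H=\lambda^{|H|}\cdot(F/H)$;
\item $F/H\equiv F^{(|H|)}$ modulo any ideal containing $p$ and $H$;
\item $I_h(F/H)$ and $I_h(F)$ have the same radical;
\item $F/F[p^r]$ is defined over $Q$ itself, and is congruent to $F^{(p^{hr})}$ modulo $I_h(F)$. There is an isomorphism $\iota\colon F\rightarrow F/F[p^r]$ over $Q$ with $f_{F[p^r]}=\iota\circ[p^r]$.
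\end{enumerate}
\end{lemma}
\begin{proof}
The ring $Q[[x]]$ is free over $Q[[f_H]]$ on $1,\ldots,x^{|H|-1}$, so $Q[[f_H]]$ is the ring of invariants for translation by $H$. The same holds in two variables, so $f_H(x_1+_Fx_2)$ is a series in $f_H(x_1)$ and $f_H(x_2)$. This defines $F/H$, and (1) and (2) may be read off from the formula for $f_H$. Over any residue field of $Q$, the homomorphism $f_H$ is nonzero, so its source and target have equal heights. This gives (3). Finally, $f_{F[p^r]}$ is the norm of $x$ to the subring of series in $[p^r](x)$. It therefore has the form $\iota\circ[p^r]$, and $\iota$ is invertible by comparing Weierstrass degrees. Modulo $I_h(F)$, this subring consists of the series in $x^{p^{hr}}$, and the norm of $x$ is $x^{p^{hr}}$.
\end{proof}

\begin{defn}
Suppose that $v_h(F)=1$. Let $\gamma_H(F)$ be the unique $(p^h-1)$th root of $v_h(F/H)$ lying in $1+\fn$. The \textit{normalized quotient} $F\dq H$ is defined by
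\[
F/H=\gamma_H(F)\cdot(F\dq H),
\]
so that $v_h(F\dq H)=1$.
\tqed
\end{defn}

The unit $\gamma_H(F)$ is congruent to $1$ modulo any ideal for which $v_h(F/H)$ is. It follows that normalized quotients are also transitive and satisfy (2)--(4) above.

\begin{rmk}\label{rmk:twoheights}
We will twice encounter an inclusion $Q_+\subset Q$ of local adic domains which is not a local map, with a law $F$ of height $n$ over $Q_+$ and of smaller height over $Q$. A torsion point of $F$ in $\fm_Q$ is a root of a Weierstrass polynomial over $Q_+$. Thus, after finite extensions, the subgroups of $F$ over $Q$ are those subgroups over $Q_+$ which lie in $\fm_Q$. We call these \textit{connected}. The quotient by a connected subgroup is the same over either ring, as $Q_+$ is also complete for the ideal $Q_+\cap\fm_Q$. The normalized quotients are different.
\tqed
\end{rmk}

\subsection{Norm-coherent laws}

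Let $G$ be a universal deformation \cite{lt} of a law of height $n$ over a finite field $k$, defined over $\calO\cong W(k)[[u_1,\ldots,u_{n-1}]]$. Let $\chi\colon\calO\rightarrow Q$ be a local map to a local adic domain and $H$ a subgroup of $\chi G$. The deformation $(\chi G)/H$ is classified by a local map
\[
\chi/H\colon\calO\rightarrow Q
\]
which induces $\chi^{|H|}$ on residue fields. This construction is transitive in $H$, and there is an automorphism $\psi$ of $\calO$ such that $\chi/H=\chi\circ\psi^r$ when $H$ is the $p^r$-torsion. Call $G$ \textit{norm-coherent} if the laws $(\chi G)/H$ and $(\chi/H)G$ are always equal, rather than just isomorphic.

\begin{theorem}[\cite{ando}, \cite{zhu}]\label{thm:ando}
Among the laws related to $G$ by an isomorphism reducing to the identity, exactly one is norm-coherent.
\qed
\end{theorem}

We also use the \textit{rigidity} of homomorphisms: a homomorphism between laws of finite height over a local adic domain is determined by its reduction. For norm-coherent $G$, this implies that $H$ is determined by $|H|$ and $\chi/H$.

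Call a law \textit{canonical} if it is of the form $\chi G$ with $\chi$ local and $G$ norm-coherent. Quotients of canonical laws are canonical.

\begin{lemma}\label{lem:canonical}
\hphantom{x}
\begin{enumerate}
\item Suppose $G/G[p^j]=\gamma\cdot\psi^jG$ for some $j\geq 1$ and $\gamma\in1+\fm_\calO$. Then $\lambda\cdot G$ is norm-coherent for some $\lambda\in 1+\fm_\calO$.
\item Suppose that $Q$ has finite residue field and $\lambda\in1+\fm_Q$. If $F$ and $\lambda\cdot F$ are both canonical, then $\lambda=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1)~~This is Ando's uniqueness argument. The map $\lambda\mapsto\psi^{-j}(\lambda^{p^{nj}}\gamma)$ is a contraction of $1+\fm_\calO$. Let $\lambda$ be its fixed point and $G'=\lambda\cdot G$, so that $G'/G'[p^j]=\psi^jG'$. Let $x(1+\epsilon(x))$ be the isomorphism to $G'$ from the norm-coherent law of Theorem \ref{thm:ando}, and let $f$ be the quotient of the latter by its $p^j$-torsion. Rigidity gives
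\[
1+(\psi^j\epsilon)(f(x))=\Nm_f(1+\epsilon).
\]
As $f$ is purely inseparable modulo $\fm_\calO$, its trace vanishes modulo $\fm_\calO$. Hence $\epsilon\equiv 0$ modulo $\fm_\calO^i$ implies $\epsilon\equiv0$ modulo $\fm_\calO^{i+1}$ for $i\geq 1$, and so $\epsilon=0$.

(2)~~The two laws have the same reduction, so by Theorem \ref{thm:ando} they are base changes of the same norm-coherent law. They are isomorphic as deformations by $x\mapsto\lambda x$, so their classifying maps agree. Thus $x\mapsto\lambda x$ is an automorphism reducing to the identity, and rigidity applies.
\end{proof}

\subsection{Cones}

Fix $n\geq 1$, and write $V=\bbZ_p[v_1,\ldots,v_n]$. Given a graded quotient $S$ of $\bbL$, say that a law \textit{belongs to $S$} if its classifying map factors through $S$. This condition is preserved by scaling.

\begin{defn}\label{def:cone}
An \textit{isogeny cone of type $n$} is a graded quotient $S$ of $\bbL$ such that
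\begin{enumerate}
\item The map $V\rightarrow S$ is finite and injective;
\item If $F$ is a law of height $n$ over a local adic domain and $F$ belongs to $S$, then $F/H$ belongs to $S$ for every subgroup $H$.
\tqed
\end{enumerate}
\end{defn}

Fix such an $S$ until the end of Section \ref{sec:divisibility}. Make
\[
\Lambda_+=\bbZ_p[[u_1,\ldots,u_{n-1}]]
\]
into a $V$-algebra by $v_i\mapsto u_i$ for $i<n$ and $v_n\mapsto 1$, and set $S_+=\Lambda_+\otimes_VS$. A \textit{branch} is a quotient domain $B$ of $S_+$ into which $\Lambda_+$ injects. By (1), the set of branches is finite and nonempty. Each branch is a local adic domain carrying a law $F_B$.

Call a law $F$ of height $n$ over a local adic domain $Q$ \textit{generic} if it belongs to $S$, satisfies $v_n(F)=1$, and the map $\Lambda_+\rightarrow Q$ sending $u_i$ to $v_i(F)$ is finite and injective. Equivalently, $F$ is the base change of some $F_B$ along a finite injection $B\rightarrow Q$. The branch and the injection are determined by $F$. If $F$ is generic then so is $F\dq H$: the map from $\Lambda_+$ is finite by Lemma \ref{lem:lubin}(3), and is then injective as $Q$ has dimension $n$.

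\begin{prop}\label{prop:theta}
\hphantom{x}
\begin{enumerate}
\item There is a branch of the form $\calO=W(k)\otimes_{\bbZ_p}\Lambda_+$ for which $F_\calO$ is a scalar multiple of a norm-coherent universal deformation.
\item There are an integer $d\geq1$ and units $\Theta(F)\in Q^\times$, defined for all generic $F$ and natural in finite injections, such that for every subgroup $H$,
\[
\gamma_H(F)^d\,\Theta(F\dq H)=\Theta(F)^{|H|}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
(1)~~Send a branch $B$ to the branch underlying the generic law $F_B\dq F_B[p]$. This is a self-map of a finite nonempty set, so it has periodic points. We show that every periodic branch $B$ is as in (1).

If $B$ has period $j$, there is a finite injection $\phi\colon B\rightarrow B$ with $\phi F_B=F_B\dq F_B[p^j]$. This law is isomorphic to $F_B$, so $\phi(I_n)B=I_nB$. The ranks of $B$ over $\Lambda_+$ and over $\phi(\Lambda_+)$ are both equal to the multiplicity of this ideal, computed using lengths of abelian groups. Hence $\phi$ is birational, and extends to an automorphism of the normalization of $B$. The normalization is finite over $B$, so the chain $B\subset\phi^{-1}B\subset\phi^{-2}B\subset\cdots$ stabilizes. Thus $\phi$ is an automorphism of $B$.

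The Artinian local ring $B/I_n$ is generated by the coefficients of $F_B$. By Lemma \ref{lem:lubin}(4), the automorphism $\phi$ acts on it as the $p^{nj}$th power map, so it is a field $k$. It follows that $B=W(k)\otimes\Lambda_+$, that $F_B$ is a universal deformation, and that $\phi=\psi^j$. By Lemma \ref{lem:canonical}(1), $F_B$ is a multiple of a norm-coherent law by a scalar in $1+\fm_B$.

(2)~~Let $m$ be the number of branches and $d=p^{nm}$. For any generic $F$, the branch underlying $F\dq F[p^m]$ is periodic. So there is $\Theta(F)\in1+\fm_Q$ such that $F/F[p^m]$ is $\Theta(F)$ times a canonical law. It is unique, and hence natural, by Lemma \ref{lem:canonical}(2).

Now compute the quotient of $F$ by $[p^m]^{-1}H$ in two ways. Dividing first by $F[p^m]$ shows that it is $\Theta(F)^{|H|}$ times a canonical law. Dividing first by $H$ shows that it is $\gamma_H(F)^d\Theta(F\dq H)$ times a canonical law. These scalars agree by Lemma \ref{lem:canonical}(2).
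\end{proof}

\section{The stratum of height $n-1$}\label{sec:stratum}

Assume now that $n\geq 2$, and set $t=n-1$ and $q=p^t$. Starting from the branch $\calO$ of Proposition \ref{prop:theta}, we construct a lift of the $q$th power map along the locus of height $t$, and study its iterates.

\subsection{Charts}

Let $D$ be the completion of $\bbZ_p[v_1,\ldots,v_{t-1},s]$ at $I=(p,v_1,\ldots,v_{t-1})$, regarded as a $V$-algebra by $v_t\mapsto1$ and $v_n\mapsto s$. Let $\Lambda$ be the completed localization of $\bbZ_p[[u_1,\ldots,u_{t-1},y]]$ at the prime $(p,u_1,\ldots,u_{t-1})$. This is a regular local ring with residue field $\bbF_p((y))$. Embed $\Lambda_+$ and $D$ in $\Lambda$ by
\[
u_t=y^{q-1},\qquad v_i=y^{1-p^i}u_i\quad(i<t),\qquad s=y^{1-p^n}.
\]
The two resulting maps $V\rightarrow\Lambda$ differ by scaling by $y$. One should picture $\Lambda$ as a punctured neighborhood of the point $s=\infty$ of the affine line $\Spec D/I$. We also write $I$ for the ideal $(p,u_1,\ldots,u_{t-1})$ in any of these rings. For a finite field $k$, set $\Lambda_k=W(k)\otimes_{\bbZ_p}\Lambda$.

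\begin{lemma}\label{lem:etale}
Let $A_1\rightarrow A_2$ be the localization at $I$ of one of the maps
\[
D\rightarrow\Lambda_k,\qquad W(k)\otimes\Lambda_+\rightarrow\Lambda_k,\qquad\bbZ_p[u_1,\ldots,u_t]\rightarrow\Lambda_+.
\]
Let $A_1\rightarrow Q$ be a local map to a complete Noetherian local ring. Then each extension of its reduction to the residue field of $A_2$ lifts uniquely to an extension $A_2\rightarrow Q$.
\end{lemma}
\begin{proof}
The map $A_1\rightarrow A_2$ carries a regular system of parameters to a regular system of parameters, so it is flat and its closed fiber is the extension of residue fields. These fields share a $p$-basis, namely $s$ in the first case and $u_t$ in the others. So the closed fiber is formally \'etale, and $A_1\rightarrow A_2$ is formally \'etale for the adic topologies; see \cite[$0_{\mathrm{IV}}$.19.7.1]{ega}.
\end{proof}

\subsection{A lift of Frobenius}

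Fix $\calO=W(k)\otimes\Lambda_+\subset\Lambda_k$ as in Proposition \ref{prop:theta}, with its norm-coherent law $G$. From now on, $F$ denotes the law
\[
F=y^{-1}\cdot F_\calO=\lambda\cdot G
\]
over $\Lambda_k$, where $\lambda\in\Lambda_k^\times$. It has height $t$, with $v_t(F)=1$ and $v_n(F)=s$.

Fix an algebraic closure of $\Frac\Lambda_k$. Write $\ol\Lambda$, $\ol\calO$, and $\ol A$ for the integral closures in it of $\Lambda$, $\calO$, and $D$. The ring $\ol\Lambda$ contains the other two, and is local, with maximal ideal $\fM$. Maps into these rings are always understood to land in finite extensions of $\Lambda$, $\calO$, and $D$ respectively.

Let $c$ be a power of $p$. Say that a local map $\chi\colon\calO\rightarrow\ol\calO$ has \textit{exponent} $c$ if $\chi(x)\equiv x^c$ modulo $\fM$ for all $x$. By Lemma \ref{lem:etale}, it then extends uniquely to a map $\Lambda_k\rightarrow\ol\Lambda$ satisfying the same congruence, which we again call $\chi$.

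\begin{lemma}\label{lem:exponent}
Let $\chi\colon\calO\rightarrow\ol\calO$ be local, and let $H\subset\fM$ be a subgroup of $\chi G$. Then $\chi/H\equiv\chi^{|H|}$ modulo $\fM$. If $\chi$ has an exponent, then so does $\chi/H$, and
\[
(\chi F)\dq H=(\chi/H)F,\qquad\gamma_H(\chi F)=\frac{\chi(\lambda)^{|H|}}{(\chi/H)(\lambda)}.
\]
\end{lemma}
\begin{proof}
Modulo $\fM\cap\ol\calO$, the maps $\chi/H$ and $\chi^{|H|}$ classify the same deformation by Lemma \ref{lem:lubin}(2), so they agree. If $\chi$ has an exponent, norm-coherence gives
\[
(\chi F)/H=\chi(\lambda)^{|H|}\cdot(\chi/H)G=\frac{\chi(\lambda)^{|H|}}{(\chi/H)(\lambda)}\cdot(\chi/H)F.
\]
The last scalar lies in $1+\fM$, and the last law has $v_t=1$.
\end{proof}

Let $A_0\subset\Lambda_k$ be the $D$-algebra generated by the coefficients of $F$. It is a quotient of $D\otimes_VS$, so is finite over $D$. Let $K=\Frac A_0$ and $\ol K=\Frac\ol A$, and let $A\subset\Lambda_k$ be the normalization of $A_0$. Then $A$ is finite over $D$, and is an adic domain for the radical of $IA$. The subgroups of $F$ over $\ol A$ are the same as those over $\ol\Lambda$.

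A \textit{point} is an injection $a\colon A\rightarrow\ol A$ sending $I$ into the radical of $I\ol A$. Write $F_a=aF$. A point $a$ is determined by $F_a$, even among all maps $A\rightarrow\ol\Lambda$ sending $I$ into $\fM$. Indeed, the law determines such a map on $D$ by continuity, hence on $A_0$, and hence on $A$ by taking fractions.

\begin{prop}\label{prop:frobenius}
\hphantom{x}
\begin{enumerate}
\item For each subgroup $H$ of $F$, there is a point with law $F\dq H$.
\item The point with law $F\dq F[p]$ is a finite injection $\Psi\colon A\rightarrow A$ satisfying $\Psi(I)A=IA$ and $[K:\Psi K]=q$.
\end{enumerate}
\end{prop}
\begin{proof}
(1)~~Restrict $\id/H\colon\Lambda_k\rightarrow\ol\Lambda$ to $A$. The law $F\dq H$ is defined over a finite extension $A'$ of $A$, so by continuity this map sends $A_0$ into $A'$. By Lemma \ref{lem:lubin}, the image of $I$ generates an ideal with the same radical as $IA'$, and $s$ is sent to $s^{|H|}$ modulo this radical. Thus $A'$ is finite over the image of $D$. Comparing dimensions, the map is injective on $D$, and therefore on $A$.

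(2)~~By Lemma \ref{lem:lubin}(4), here we may take $A'=A$, and we have $\Psi(I)A=IA$ and $\Psi(s)\equiv s^q$ modulo $IA$. As $A$ is normal, $\Psi(A)\subset A$. The rank of $A$ over $D$ is the multiplicity of $(I,s)A$. Its rank over $\Psi D$ is the multiplicity of $(\Psi I,\Psi s)A=(I,s^q)A$, which is $q$ times as large.
\end{proof}

\subsection{Fibers}\label{ssec:fibers}

Fix $r\geq 1$. Let $\Omega$ be the set of embeddings $a\colon K\rightarrow\ol K$ with $a\circ\Psi^r=\Psi^r$, and let $\Gamma=\Gal(\ol K/\Psi^rK)$. Then $|\Omega|=q^r$, and $\Gamma$ acts transitively on $\Omega$. The group $\Gamma$ preserves $\ol A$ and $I\ol A=\Psi^r(I)\ol A$, so the elements of $\Omega$ are points.

Let $T\cong(\bbZ/p^r)^t$ be the $p^r$-torsion of $\Psi^rF$. For $a\in\Omega$, Lemma \ref{lem:lubin}(4) provides an isomorphism
\[
\iota_a\colon F_a\rightarrow F_a\dq F_a[p^r]=\Psi^rF,
\]
by which we regard each subgroup $H\subset T$ as a subgroup of $F_a$. Conjugating Proposition \ref{prop:frobenius}(1) by $\Gamma$, there is a point $a/H$ with law $F_a\dq H$. For $\sigma\in\Gamma$, we have
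\[
\sigma\circ(a/H)=(\sigma a)/(\sigma H),\qquad\sigma(\gamma_H(F_a))=\gamma_{\sigma H}(F_{\sigma a}).
\]

The following is a finite-level form of Serre--Tate coordinates (cf.\ \cite{katz}). It reflects the fact that, where the height is $t$, the $p$-divisible group of $G$ has an \'etale quotient of height one.

\begin{prop}\label{prop:fibers}
There are a simply transitive action of $T$ on $\Omega$ and units $\lambda_a\in\ol\Lambda$ for $a\in\Omega$ such that
\begin{enumerate}
\item $a/H=a'/H$ if and only if $a'-a\in H$;
\item In this case, $\gamma_H(F_a)/\gamma_H(F_{a'})=(\lambda_a/\lambda_{a'})^{|H|}$.
\end{enumerate}
\end{prop}
\begin{proof}
We work with laws of height $n$ over $\ol\calO$, and call a subgroup connected if it lies in $\fM$. Observe that a quotient map carries the connected torsion onto the connected torsion.

For any subgroup $E$ of $G$, set $\chi_E=(\id/E)\circ\psi^{-r}$. The quotient of $\chi_EG$ by its $p^r$-torsion is $G/E$. Write the quotient map as $j_E\circ[p^r]$, with $j_E\colon\chi_EG\rightarrow G/E$ an isomorphism. Transitivity of quotients shows that, for any subgroup $H$ of $\chi_EG$,
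\begin{equation}\label{eq:chi}
\chi_E/H=\chi_{E'},\qquad\text{where }E'/E=j_E(H).
\end{equation}

Let $G_1$ be the quotient of $G$ by its connected $p^r$-torsion. By Lemma \ref{lem:exponent}, $\Psi^rF$ is a scalar multiple of $G_1$, and this identifies $T$ with the connected part of $G_1[p^r]\cong(\bbZ/p^r)^n$. The complements to $T$ in $G_1[p^r]$ form a torsor under
\[
\Hom(G_1[p^r]/T,T)\cong T.
\]
Two complements $C$ and $C'$ differ by an element of $H\subset T$ exactly when $C+H=C'+H$. For a subgroup $C$ of $G_1$ with preimage $E$ in $G$, we abbreviate $\chi_C=\chi_E$ and $j_C=j_E$.

Let $C$ be a complement. The quotient map $f_C\colon G_1\rightarrow G_1/C$ is bijective on connected torsion. By \eqref{eq:chi}, the quotient of $\chi_C$ by its connected $p^r$-torsion is therefore $\chi_{C+T}=\chi_{G_1[p^r]}$. This is independent of $C$. The image of $G[p^r]$ is one complement, and for it $\chi_C=\id$. So all of these quotients equal the quotient of $\id$ by the connected $p^r$-torsion of $G$. By Lemma \ref{lem:exponent}, $\chi_C(x)^{q^r}\equiv x^{q^r}$ modulo $\fM$, so $\chi_C$ has exponent $1$. By the same lemma, $\chi_C\Psi^rF=\Psi^rF$. Thus $\chi_C$ restricts to an element $a_C\in\Omega$.

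Let $f\colon\chi_CG\rightarrow G_1$ be the quotient by the connected $p^r$-torsion. Both $f_C\circ f$ and $j_C\circ[p^r]$ reduce to $x^{p^{nr}}$ modulo the maximal ideal of $\ol\calO$, so they are equal by rigidity. On connected torsion, $f$ corresponds under scaling to $\iota_{a_C}\circ[p^r]$, so there $j_C=f_C\circ\iota_{a_C}$. Now \eqref{eq:chi} gives
\[
\chi_C/H=\chi_{C+H}
\]
for all $H\subset T$. By Lemma \ref{lem:exponent}, this map restricts to $a_C/H$ on $A$. It has exponent $|H|$, so by Lemma \ref{lem:etale} it is determined by this restriction. Using rigidity once more, we conclude that $a_C/H=a_{C'}/H$ if and only if $C+H=C'+H$.

Taking $H=0$, the map $C\mapsto a_C$ is injective. Both sets have $q^r$ elements, so it is a bijection onto $\Omega$. This proves (1), and (2) follows from Lemma \ref{lem:exponent} with $\lambda_{a_C}=\chi_C(\lambda)$.
\end{proof}

\subsection{Ramification}

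By a \textit{divisor} we mean a height one prime $\fq\subset A$ not containing $p$. As $\Psi$ is finite and injective and $A$ is normal, $\tau(\fq)=\Psi^{-1}(\fq)$ defines a surjective self-map of the set of divisors. Define the ramification index $e_r(\fq)$ by
\[
\ord_\fq\circ\Psi^r=e_r(\fq)\cdot\ord_{\tau^r\fq},\qquad\text{so that}\qquad e_r(\fq)=\prod_{0\leq i<r}e_1(\tau^i\fq).
\]

We need a weak form of the classical irreducibility of the Tate module of a one-dimensional formal group; cf.\ \cite{serre}.

\begin{lemma}\label{lem:noline}
Suppose $t\geq 2$. Let $\ol\fq\subset\ol A$ be a prime over a divisor $\fq$, with decomposition group $\Delta\subset\Gal(\ol K/K)$. Then the cyclic subgroups of $F$ which are stable under $\Delta$ have bounded order.
\end{lemma}
\begin{proof}
If not, K\"onig's lemma gives a chain $C_1\subset C_2\subset\cdots$ of stable cyclic subgroups with $|C_j|=p^j$. Every maximal ideal of $A$ contains $I$, so there is a $\bbZ$-valued valuation $\nu$ of $\Frac(A/\fq)$ which is nonnegative on $A/\fq$ and positive on $I$. Extend it to $\ol A/\ol\fq$. Torsion points remain distinct in this ring, as it has characteristic zero. The generators of $C_j$ are unit multiples of each other, so they have a common valuation $0<\nu_j<\infty$.

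The coefficients of $[p](x)$ in degrees below $q$ lie in $IA$, so $\nu_j\geq\min(1+\nu_{j+1},q\nu_{j+1})$. Hence $\nu_{j+1}\leq\nu_j/q$ for all large $j$. The product of the nonzero elements of $C_j$ is fixed by $\Delta$, so it reduces to an element of $\Frac(A/\fq)$. Its valuation
\[
\sum_{1\leq i\leq j}(p^i-p^{i-1})\nu_i
\]
is therefore an integer. These integers increase strictly with $j$, and they are bounded because $q>p$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:ram}
Suppose $t\geq2$. There is an integer $e\geq 1$ which is divisible by $e_r(\fq)$ for all $r$ and all divisors $\fq$.
\end{prop}
\begin{proof}
We first show that $e_r(\fq)$ is bounded in $r$ for each fixed $\fq$. Choose $\ol\fq$ and $\Delta$ as above. The inertia subgroup of $\Gamma$ at $\ol\fq$ acts trivially on $T$, as the elements of $T$ are distinct modulo $\ol\fq$. The residue characteristic is zero, so it acts on $\Omega$ through a cyclic group, generated say by $\sigma$, and the orbit $Z$ of $\id\in\Omega$ has $e_r(\fq)$ elements.

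Let $H\subset T$ be the cyclic subgroup generated by the difference $\sigma-\id$ in the torsor $\Omega$. Then $\sigma/H=\id/H$. As $\sigma H=H$, composing with powers of $\sigma$ gives $a/H=\id/H$ for all $a\in Z$. By Proposition \ref{prop:fibers}, $H$ is the smallest subgroup with this property, and $|H|\geq|Z|=e_r(\fq)$. The group $\Delta$ fixes $\id$ and normalizes inertia, so it preserves $Z$, and thus $H$. As $\iota_\id$ is defined over $A$, the corresponding cyclic subgroup of $F$ is stable under $\Delta$. Lemma \ref{lem:noline} now bounds $e_r(\fq)$.

It follows from the product formula for $e_r$ that $e_1(\fq)=1$ whenever $\fq$ is periodic under $\tau$. So a divisor with $e_1>1$ occurs at most once in any sequence $\fq,\tau\fq,\tau^2\fq,\ldots$. There are only finitely many such divisors, as $K/\Psi K$ is separable. We may therefore take $e=\prod_\fq e_1(\fq)$.
\end{proof}

\section{Divisibility}\label{sec:divisibility}

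We now extract the roots promised in the introduction, and compute their degrees. Retain the notation of Section \ref{sec:stratum}, in particular the integer $r$, and set
\[
N=p^{r(t-1)},\qquad\text{so that}\qquad p^rN=q^r=|T|.
\]

\subsection{Descent}

Abbreviate $\gamma=\gamma_{F[p^r]}(F)\in A^\times$. Thus $a(\gamma)=\gamma_T(F_a)$ for $a\in\Omega$.

\begin{prop}\label{prop:descent}
There are $w,z\in K^\times$ such that
\begin{enumerate}
\item $a(w)/a'(w)=\gamma_H(F_a)/\gamma_H(F_{a'})$ whenever $a'-a\in H$ and $|H|=p^r$;
\item $\gamma=w^N\,\Psi^r(z)$.
\end{enumerate}
\end{prop}
\begin{proof}
Set $\mu(a,a')=(\lambda_a/\lambda_{a'})^{p^r}$, so that $\mu(a,a')\mu(a',a'')=\mu(a,a'')$. Every element of $T$ lies in a subgroup of order $p^r$. If $H$ is such a subgroup containing $a'-a$, then
\[
\mu(a,a')=\gamma_H(F_a)/\gamma_H(F_{a'})
\]
by Proposition \ref{prop:fibers}. This expression shows that $\mu$ takes values in $\ol K^\times$ and is $\Gamma$-equivariant. Thus $\sigma\mapsto\mu(\sigma,\id)$ is a continuous $1$-cocycle on $\Gamma$. By Hilbert's Theorem 90, it equals $\sigma(w)/w$ for some $w\in\ol K^\times$. It is trivial on $\Gal(\ol K/K)$, so $w\in K$. Then $\mu(a,a')=a(w)/a'(w)$, proving (1).

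Proposition \ref{prop:fibers} applied to $H=T$ gives $a(\gamma)/a'(\gamma)=\mu(a,a')^N$. So $\gamma/w^N$ is fixed by $\Gamma$, and lies in $\Psi^rK$.
\end{proof}

\subsection{Behavior at infinity}

Set
\[
A_\infty=\Lambda\otimes_DA,\qquad K_\infty=\Frac(\Lambda)\otimes_DA.
\]
The ring $K_\infty$ is the total ring of fractions of $A_\infty$, and is a finite \'etale algebra over $\Frac\Lambda$. Its factors need not all come from the branch $\calO$, which is why Proposition \ref{prop:theta}(2) was stated for all branches.

\begin{lemma}\label{lem:basechange}
The map $\Psi$ extends to an injective endomorphism of $A_\infty$, and of $K_\infty$, whose restriction to $\Lambda$ reduces to the $q$th power map of $\bbF_p((y))$. Moreover,
\[
A_\infty=\Psi^r(A_\infty)\otimes_{\Psi^rA}A,\qquad K_\infty=\Psi^r(K_\infty)\otimes_{\Psi^rK}K.
\]
\end{lemma}
\begin{proof}
Let $\fn$ be the radical of $IA$. The ring $A_\infty$ is a finite product of complete local rings. As $\bbF_p((y))$ is separable over $\bbF_p(s)$, the product of their residue fields is $A_\infty/\fn A_\infty=\bbF_p((y))\otimes_{\bbF_p[s]}A/\fn$. Lemma \ref{lem:etale} extends $\Psi|_D$ to a map $\Lambda\rightarrow A_\infty$ lifting the $q$th power map, and this defines $\Psi$ on $A_\infty$.

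Consider the induced map $\Lambda\otimes_{D,\Psi}A\rightarrow A_\infty$ of flat $\fn$-adically complete $A$-algebras. Modulo $\fn$, it is a base change of the $t$-fold relative Frobenius of $\bbF_p((y))$ over $\bbF_p[s]$. That is an isomorphism, as $s$ is a $p$-basis. So the map is an isomorphism, which says that $\Psi$ on $A_\infty$ is the flat base change of $\Psi$ on $A$. In particular it is injective, and $A_\infty$ is finite and torsion-free over $\Psi(\Lambda)$. The remaining claims follow by iterating and passing to total rings of fractions.
\end{proof}

The law $y\cdot F$ over $A_\infty$ has $v_n=1$ and $v_i=u_i$ for $i<n$, so it defines a map of $\Lambda_+$-algebras
\[
\rho\colon S_+\rightarrow A_\infty.
\]
The image of $S_+$ in each factor of $K_\infty$ is a branch $B$. Let $\Theta\in K_\infty^\times$ be the element with components $\Theta(F_B)$, and set
\[
\theta=y^{-d}\,\Theta,
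\]
where $d$ is as in Proposition \ref{prop:theta}. Note that $\theta$ does not depend on $r$.

Choose a factor of $\Psi^r(K_\infty)$, and embed it over $\Psi^rK$ into an algebraically closed field $L$ containing $\ol K$. By Lemma \ref{lem:basechange}, the extensions of the resulting map $\Psi^r(K_\infty)\rightarrow L$ to $K_\infty$ are indexed by $\Omega$. Write $\alpha_a\colon K_\infty\rightarrow L$ for the one restricting to $a$ on $K$.

\begin{lemma}\label{lem:infinity}
For a fixed subgroup $H\subset T$, the element
\[
\alpha_a(\theta)^{|H|}\,\gamma_H(F_a)^{-d}\in L
\]
depends on $a$ only through $a/H$. When $H=T$, it equals $\alpha_a(\Psi^r\theta)$.
\end{lemma}
\begin{proof}
Choose a finite extension of $A$ inside $\ol A$ containing $T$ and the images of all the points $a/H$. Let $Q\subset L$ be generated by it and the image of $\Psi^r\Lambda$. Then $Q$ is a local adic domain containing each $\alpha_a(A_\infty)$. The maps $\alpha_a$ all induce the same embedding of $\bbF_p((y))$ in the residue field of $Q$, as their $q^r$th powers do.

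Abbreviate $\alpha=\alpha_a$. By Lemma \ref{lem:etale}, the point $a/H$ extends uniquely to a map $\alpha'\colon A_\infty\rightarrow Q$ inducing $\alpha^{|H|}$ on $\bbF_p((y))$. The map $\alpha'$ depends only on $a/H$, and it equals $\alpha\circ\Psi^r$ when $H=T$.

The law $F_+=\alpha(y)\cdot F_a$ is classified by $\beta=\alpha\rho$. Let $Q_+\subset Q$ be generated by $\beta(S_+)$ and the elements of $H$, regarded as points of $F_+$. Then $F_+$ is a generic law of height $n$ over $Q_+$, and we are in the situation of Remark \ref{rmk:twoheights}. Write
\[
F_+/H=\kappa\cdot F_+'
\]
for its normalized quotient at height $n$, and let $\beta'\colon S_+\rightarrow Q_+$ classify $F_+'$. Modulo $\fp=Q_+\cap\fm_Q$, the law $F_+/H$ is $F_+^{(|H|)}$. Hence $\kappa\equiv1$ and $\beta'\equiv\beta^{|H|}$ modulo $\fp$.

We claim that $\beta'=\alpha'\rho$. Computing $F_+/H$ at height $t$ instead gives
\[
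F_+'=\zeta\cdot\alpha'(y\cdot F),\qquad\zeta=\frac{\alpha(y)^{|H|}\,\gamma_H(F_a)}{\kappa\,\alpha'(y)}.
\]
Both $F_+'$ and $\alpha'(y\cdot F)$ have $v_n=1$, so $\zeta^{p^n-1}=1$. As $\zeta\in1+\fm_Q$, we find $\zeta=1$. So $\beta'$ and $\alpha'\rho$ agree on $S$, and in particular on $u_1,\ldots,u_t$. On $\Lambda_+$, both are congruent to $\beta^{|H|}$ modulo $\fm_Q$. They therefore agree on $\Lambda_+$ by the third case of Lemma \ref{lem:etale}, and this proves the claim.

By Proposition \ref{prop:theta} we have $\kappa^d\Theta(F_+')=\Theta(F_+)^{|H|}$. Together with $\zeta=1$, this gives
\[
\alpha(\theta)^{|H|}\,\gamma_H(F_a)^{-d}=\alpha'(y)^{-d}\,\Theta(F_+').
\]
By the claim, $\Theta(F_+')$ is the image under $\alpha'\rho$ of $\Theta(F_B)$, where $B=S_+/\ker(\alpha'\rho)$. So the right side depends only on $\alpha'$. When $\alpha'=\alpha\circ\Psi^r$, it is $\alpha(\Psi^r\theta)$ by the definition of $\theta$.
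\end{proof}

\begin{prop}\label{prop:power}
Let $z$ be as in Proposition \ref{prop:descent}. Then $z^d\theta$ is an $N$th power in $K_\infty^\times$.
\end{prop}
\begin{proof}
Given $a,a'\in\Omega$, choose $H$ of order $p^r$ containing $a'-a$. Then $a/H=a'/H$. By Lemma \ref{lem:infinity} and Proposition \ref{prop:descent}(1), the maps $\alpha_a$ and $\alpha_{a'}$ agree on $\theta^{p^r}w^{-d}$. This holds over every factor of $\Psi^r(K_\infty)$, so
\[
\theta^{p^r}w^{-d}=\Psi^r(g)
\]
for some $g\in K_\infty^\times$. The case $H=T$ of Lemma \ref{lem:infinity} gives $\Psi^r(\theta)=\theta^{q^r}\gamma^{-d}$. Using Proposition \ref{prop:descent}(2), we obtain
\[
\Psi^r(z^d\theta)=\gamma^dw^{-dN}\cdot\theta^{q^r}\gamma^{-d}=\Psi^r(g)^N,
\]
and $\Psi^r$ is injective.
\end{proof}

\subsection{Degrees}

\begin{theorem}\label{thm:cone}
There is no isogeny cone of type $n\geq 3$.
\end{theorem}
\begin{proof}
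Suppose there is one, and apply the above with $t\geq 2$. The ring $\Lambda$ is factorial, with $p$ a prime element. So there is a homomorphism
\[
\deg\colon\Frac(\Lambda)^\times\rightarrow\bbZ
\]
which kills $p$ and sends each unit of $\Lambda$ to the $y$-adic valuation of its reduction. Write $\Nm\colon K_\infty\rightarrow\Frac\Lambda$ for the norm, which extends the norm $K\rightarrow\Frac D$, and set $m=[K:\Frac D]$.

Both $\Theta$ and $\Theta^{-1}$ are integral over $\Lambda_+$. So $\Nm(\Theta)$ is a unit of $\Lambda$ whose reduction is a unit of $\bbF_p[[y]]$, and
\[
\deg\Nm(\theta)=-dm.
\]

As $\gamma$ is a unit of $A$, Proposition \ref{prop:descent}(2) gives $e_r(\fq)\ord_{\tau^r\fq}(z)=-N\ord_\fq(w)$ for every divisor $\fq$. By Proposition \ref{prop:ram} and surjectivity of $\tau$, the order of $z^e$ along every divisor is divisible by $N$. The ring $D$ is regular, and its Picard group injects into that of $D/I=\bbF_p[s]$, so it is factorial. Thus $\Nm(z)^e$ is the product of a power of $p$, a unit of $D$, and an $N$th power. Units of $D$ reduce to constants, so
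\[
e\deg\Nm(z)\equiv0\pmod N.
\]

By Proposition \ref{prop:power}, $d\deg\Nm(z)-dm\equiv0$ modulo $N$. Multiplying by $e$, we see that $N=p^{r(t-1)}$ divides $edm$. The positive integer $edm$ does not depend on $r$, so this fails for large $r$.
\end{proof}

\section{Complex oriented rings}\label{sec:rings}

It remains to produce an isogeny cone from a ring spectrum. In the first two subsections, $R$ is an $\bbH_\infty$ ring of fp-type $n\geq 1$ equipped with an $\bbH_\infty$ map $MU\rightarrow R$. As $R$ is $p$-complete, this extends over $MU_p^\wedge$. Write $S$ for the image of $\bbL\rightarrow\pi_\ast R$.

\subsection{Finiteness}

\begin{lemma}\label{lem:fg}
The $V$-module $\pi_\ast R$ is finitely generated, and $K(n)\wedge R\neq0$.
\end{lemma}
\begin{proof}
Set $X_1=S^0/p$. Using the periodicity theorem \cite[Theorem 9]{hs}, inductively let $X_{i+1}$ be the cofiber of a self-map $f_i$ of $X_i$ which induces a power of $v_i$ on $K(i)$-homology and zero on the other Morava $K$-theories. The ring $MU_\ast\End(X_i)$ acts on $M_i=\pi_\ast(R\wedge X_i)$. In this ring, a power of $f_i$ differs from a power of the central element $v_i$ by an element which vanishes in every Morava $K$-theory, and so is nilpotent \cite[Theorem 3]{hs}. As $p$ is also nilpotent, some further power of $f_i$ equals a power of $v_i$.

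The group $M_{n+1}$ is finite. Each $M_i$ is bounded below, and $M_i/f_iM_i\subset M_{i+1}$. By the graded Nakayama lemma and downward induction, $M_i$ is finitely generated over $V[f_i]$, and hence over $V$, for $1\leq i\leq n$. Thus $(\pi_\ast R)/p\subset M_1$ is finitely generated. As $R$ is $p$-complete, each $\pi_jR$ is then a finitely generated $\bbZ_p$-module, and $\pi_\ast R$ is finitely generated over $V$ by Nakayama's lemma.

The module $M_n$ is infinite, finitely generated, and killed by a power of $I_n$, so $v_n^{-1}M_n\neq 0$. Thus $R\wedge X_n[f_n^{-1}]\neq0$. This spectrum is a retract of $R\wedge MU\wedge X_n[f_n^{-1}]$, and $MU\wedge X_n[f_n^{-1}]$ has the Bousfield class of $K(n)$ \cite{ravenel}.
\end{proof}

\subsection{Power operations}

\begin{lemma}\label{lem:injective}
The map $V\rightarrow S$ is injective.
\end{lemma}
\begin{proof}
Let $E$ be a Lubin--Tate spectrum of height $n$ over $\bbF_p$, with maximal ideal $\fm\subset E_0$. We use the cofreeness theorem of Burklund--Schlank--Yuan \cite[Theorem 3.4]{bsy} and Rezk \cite[Section 1]{rezk} in the following form. If $B$ is an $\bbH_\infty$ algebra in $K(n)$-local $E$-modules, then every ring map from $\pi_0B/\fm$ to a perfect field $\ell$ lifts to an $E_0$-algebra map from $\pi_0B$ to the Lubin--Tate ring $E(\ell)_0$.

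Take $B=L_{K(n)}(E\wedge R)$, which is nonzero by Lemma \ref{lem:fg}. As $\pi_0B$ is derived $\fm$-complete, $\pi_0B/\fm\neq0$, and we may take $\ell$ algebraically closed. Choosing a unit of $E_2$, we obtain a ring map $S\rightarrow\pi_0B\rightarrow E(\ell)_0$ which classifies a universal deformation. After scaling, it sends $v_n$ to $1$ and $p,v_1,\ldots,v_{n-1}$ to a regular system of parameters. So it kills no nonzero homogeneous element of $V$.
\end{proof}

\begin{prop}\label{prop:iscone}
The ring $S$ is an isogeny cone of type $n$.
\end{prop}
\begin{proof}
Condition (1) of Definition \ref{def:cone} follows from Lemmas \ref{lem:fg} and \ref{lem:injective}. By transitivity, it suffices to verify (2) when $H$ is generated by a point $\xi\in\fm_Q$ of order $p$.

We use the relation between power operations and Lubin's quotients found by Ando \cite{ando}. An $\bbH_\infty$ ring under $MU$ has total power operations $P\colon R^{2j}(X)\rightarrow R^{2pj}(X\times BC_p)$, natural in $X$ and in $\bbH_\infty$ maps under $MU$. For $MU_p^\wedge$, the cohomology of $BC_p$ is $\bbL[[x]]/([p](x))$. By Quillen \cite{quillen}, $P$ is a ring homomorphism modulo $[p](x)/x$, and sends the first Chern class $c$ of a line bundle to $\prod_{0\leq i<p}(c+_F[i](x))$. Let $F$ be classified by $\phi\colon S\rightarrow Q$. Applying $P$ to the first Chern class of a tensor product shows that $F/H$ is classified by the composite
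\[
\bbL\xrightarrow{\ P\ }\bbL[[x]]/([p](x)/x)\xrightarrow{\ \phi,\ x\mapsto\xi\ }Q.
\]

Suppose that $b\in\bbL$ is homogeneous and vanishes in $\pi_\ast R$. By naturality, $P(b)$ vanishes in $R^\ast BC_p$. By the Gysin sequence of $BC_p\rightarrow\mathbb{CP}^\infty$, a power series representing $P(b)$ becomes a multiple of $[p](x)$ in $(\pi_{2\ast}R)[[x]]$. As $S\subset\pi_{2\ast}R$ is finite, $\phi$ extends to a map from $\pi_{2\ast}R$ to a domain finite over $Q$. Evaluating there at $x=\xi$ shows that the above composite kills $b$. Thus $F/H$ belongs to $S$.
\end{proof}

\subsection{Orientations}

The search for commutative ring spectra of this kind goes back to May's question of whether $BP$ is an $\bbE_\infty$ ring \cite{may}. Forms of $BP\langle2\rangle$ were given $\bbE_\infty$ structures at $p=3$ by Hill--Lawson \cite{hl} and at $p=2$ by Lawson--Naumann \cite{ln}. Lawson \cite{lawson} and Senger \cite{senger1} used secondary operations in mod $p$ homology to show that $BP\langle n\rangle$ has no $\bbE_\infty$ structure when $n\geq 4$. Those results concern rings with the homology of $BP\langle n\rangle$, and do not cover $n=3$. Closest to our method is work of Johnson--Noel \cite{jn}, who used Quillen's formula for $P$ to rule out many $p$-typical $\bbH_\infty$ orientations for $p\leq13$; see \cite{atypical} for an extension to all primes. These results concern $p$-typical orientations only. The following places no condition on the orientation.

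\begin{theorem}\label{thm:main}
For any prime $p$ and $n\geq 0$, the following are equivalent:
\begin{enumerate}
\item $n\leq 2$;
\item There is an $\bbE_\infty$ algebra over $MU$ of fp-type $n$;
\item There is an $\bbH_\infty$ ring of fp-type $n$ receiving an $\bbH_\infty$ map from $MU$.
\end{enumerate}
\end{theorem}
\begin{proof}
That (1) implies (2) is known. One may use the $p$-completions of $H\bbZ$, of $ku$ with the Todd orientation \cite{joachim}, and of $\mathrm{tmf}_1(l)$ with $l\in\{2,3\}$ prime to $p$, which has an $\bbE_\infty$ complex orientation by Senger \cite[Theorem 1.7]{senger2}. Clearly (2) implies (3). Proposition \ref{prop:iscone} and Theorem \ref{thm:cone} show that (3) implies (1).
\end{proof}

\begin{cor}
Let $n\geq3$, and let $R$ be an $\bbH_\infty$ ring whose $p$-completion is a nonzero finite sum of suspensions of $BP\langle n\rangle_p^\wedge$. Then there is no $\bbH_\infty$ map $MU\rightarrow R$. In particular, at no prime is a form of $BP\langle3\rangle$ an $\bbE_\infty$ algebra over $MU$.
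\end{cor}
\begin{proof}
The $\bbH_\infty$ ring $R_p^\wedge$ has fp-type $n$.
\end{proof}

\begin{rmk}
The finiteness hypothesis cannot be dropped, as Lubin--Tate spectra of every height admit $\bbH_\infty$ orientations \cite{ando,zhu}. The orientation is essential to our argument: it is the source of the identity $(\lambda\cdot F)/H=\lambda^{|H|}\cdot(F/H)$ within the family $S$. We make no claim about $\bbE_\infty$ rings of fp-type $n\geq3$ which do not receive an $\bbH_\infty$ map from $MU$.
\tqed
\end{rmk}

\end{document}
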